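\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\im}{\mathrm{Im\,}}
\newcommand{\re}{\mathrm{Re\,}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sP}{\mathsf P}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{The Fractal Weyl Law for Dynamical Zeta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the zeros of the Ruelle zeta function of a horseshoe of a smooth three-dimensional flow. After almost every smooth time change, the critical strip contains $T^{1+\delta+o(1)}$ zeros of frequency at most $T$, where $\delta$ is the larger of the stable and unstable dimensions. The upper bound holds for every flow. The same law holds for almost every member of a family of Reeb flows arbitrarily close to a given one.
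\end{abstract}

\maketitle

\section{Background}

In this paper we prove a fractal Weyl law, with matching upper and lower exponents, for the zeta functions of typical Axiom A horseshoes in dimension three. Let $(\phi_t)_{t\in\R}$ be the flow of a smooth vector field $X$ on a $3$-manifold $M$. By a \emph{horseshoe} we mean a compact basic hyperbolic set $K$ which is not a fixed point, a closed orbit, an attractor or a repeller. Its \emph{Ruelle zeta function} is the product over primitive closed orbits
$$\zeta_K(\lambda)=\prod_{\gamma^\sharp\subset K}\left(1-e^{i\lambda T_\gamma^\sharp}\right),$$
which converges when $\im\lambda$ exceeds the topological entropy $h$ of $K$. Smale \cite{smale} asked whether such functions continue meromorphically to $\C$. They do, by work of Giulietti, Liverani and Pollicott \cite{glp}, Dyatlov and Zworski \cite{dz} and Dyatlov and Guillarmou \cite{dglong,dgshort}, completed by Borns-Weil and Shen \cite{bs}, who removed the orientability assumptions. We ask how many zeros the continuation has in the critical strip $0<\im\lambda\le h$. Counting with multiplicity, put
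$$\cN(T)=\#\{\lambda:\ \zeta_K(\lambda)=0,\ \im\lambda>0,\ |\re\lambda|\le T\}.$$

When $K$ is the trapped set of a convex cocompact hyperbolic surface, these zeros are scattering resonances, and $\cN(T)=O(T^{1+\delta})$ where $\delta$ is the dimension of the limit set \cite{zw99,glz}. Upper bounds of this kind go back to Sj\"ostrand \cite{sj}. They are known for many open quantum systems \cite{nsz}, for partially expanding maps \cite{afw} and for Anosov flows \cite{ft}. The \emph{fractal Weyl conjecture} \cite{lsz,glz} (see also \cite{zw17}) predicts that the exponent is attained. This was verified by Nonnenmacher and Zworski \cite{nz} in an exactly solvable toy model. For flows, the general lower bounds in strips \cite{gz,jz,jt} are sublinear in $T$. We know of no earlier example of a smooth flow with a fractal trapped set for which the predicted exponent was shown to be attained.

Let $\delta_s,\delta_u\in(0,1)$ be the Hausdorff dimensions of the intersections of $K$ with local strong stable and unstable manifolds, and put
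$$\delta=\max(\delta_s,\delta_u).$$
This number does not change under time changes. For a volume preserving flow, $\dim_HK=1+2\delta$.

\begin{thm}\label{upper}
Let $K$ be a horseshoe. Then $\zeta_K$ is holomorphic near $\{\im\lambda\ge0\}$. For every $p>\delta$ it has $O(T^p)$ zeros with $\im\lambda\ge0$ and $|\re\lambda-T|\le1$ as $T\to\infty$. In particular $\cN(T)=O(T^{1+p})$.
\end{thm}

A matching lower bound cannot hold for every flow. If the return time to a cross-section is locally constant, then $\zeta_K$ is an exponential polynomial and $\cN(T)=O(T)$. Our main result is that such behaviour is exceptional.

\begin{thm}\label{main}
Let $K$ be a horseshoe for $X$. There is a random function $\psi_\omega$, with values in a compact subset of $C^\infty(M)$ as close to $0$ as desired, which has the following property. Let $f\in C^\infty(M)$ be positive. For almost every $\omega$ with $f+\psi_\omega>0$, the flow of $X/(f+\psi_\omega)$ satisfies
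\begin{equation}\label{lower}
\cN(T)\ge T^{1+\delta}\exp\left(-C(\log T)^{9/10}\right)
\end{equation}
for all large $T$. Consequently
\begin{equation}\label{weyl}
\lim_{T\to\infty}\frac{\log \cN(T)}{\log T}=1+\delta .
\end{equation}
\end{thm}

Thus \eqref{weyl} is prevalent, in the sense of \cite{hsy}, among the smooth time changes of every horseshoe. The function $\psi_\omega$ is written down in Section \ref{srandom}. The conjecture was made for Hamiltonian systems, and we can also stay in that class.

\begin{thm}\label{contact}
Let $K$ be a horseshoe for the Reeb flow of a contact form $\alpha$. There is a random contact form $\alpha_\omega$, as close to $\alpha$ in $C^\infty$ as desired, whose Reeb flow has the same set $K$ as a horseshoe and almost surely satisfies \eqref{lower} and \eqref{weyl}, with $\dim_HK=1+2\delta$.
\end{thm}

For example, the geodesic flow of every non-elementary convex cocompact hyperbolic surface is a $C^\infty$ limit of Reeb flows obeying \eqref{weyl}. We do not prove the conjecture for the hyperbolic metric itself, and we determine only the exponent of $\cN(T)$.

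\begin{rem}
No orientability is assumed. By \cite[Lemma 2.2]{bs} we have $\zeta_K=\zeta_{K,1}/(\zeta_{K,0}\zeta_{K,2})$, where $\zeta_{K,k}$ is the determinant of the flow on $k$-forms annihilated by $\iota_X$ and twisted by the orientation bundle $\mathscr O(E_s)$. Since $\delta<1$, the series defining $\log\zeta_{K,0}$ and $\log\zeta_{K,2}$ converge absolutely for $\im\lambda\ge0$. So $\cN(T)$ also counts the Pollicott--Ruelle resonances in the upper half-plane on twisted $1$-forms.
\end{rem}

\subsection{Horseshoes}\label{shorse}
Reversing time does not change $\zeta_K$, so we assume $\delta=\delta_u$.

By \cite{bowen} there is a finite union $S$ of disjoint closed discs, transverse to $X$ and with boundary disjoint from $K$, which meets every orbit in $K$. The return map $\cR$ on $K\cap S$ is conjugate to the shift $\sigma$ on the space $\Sigma$ of bi-infinite paths in a finite strongly connected directed graph. We identify $S$ with a subset of $\R^2$ and write $\pi:\Sigma\to K\cap S$ for the conjugacy. We extend $\cR$ and the return time smoothly from a neighborhood of $K\cap S$ to $\R^2$, with compact support.

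The edges of the graph are called letters and finite paths are called words. There is one empty word at each vertex. A point of $\Sigma$ consists of a past $a$ and a future $x$, and $\Sigma^+$ is the space of futures. The cylinder $[w]$ consists of the sequences whose future starts with $w$. Juxtaposition means admissible concatenation.

Let $r_s(w)$ be the norm of $d\cR^{|w|}|_{E_s}$, and $r_u(w)$ the reciprocal of the norm of $d\cR^{|w|}|_{E_u}$, at a chosen point of $\pi[w]$. After passing to a higher block presentation, the following standard facts hold for $*\in\{s,u\}$ \cite{br,mm,pt}.
\begin{enumerate}
\item[(H1)] $r_*(ww')\asymp r_*(w)r_*(w')$ and $ce^{-C|w|}\le r_*(w)\le Ce^{-c|w|}$.
\item[(H2)] If $z,z'$ have the same past and $w$ is the longest common prefix of their futures, then $|\pi z-\pi z'|\asymp r_u(w)$. The symmetric statement holds for $r_s$.
\item[(H3)] There is an invariant probability measure with $\mu_*[w]\asymp r_*(w)^{\delta_*}$.
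\end{enumerate}
Define
$$\rho(w)=\sum_{w=w_1w_2}r_s(w_1)r_u(w_2).$$
By (H1) and (H3), for every $p\in(\delta,1]$ there is $c_p>0$ such that
\begin{equation}\label{rho}
\rho(ww')\le C\rho(w)\rho(w'),\qquad \sum_we^{c_p|w|}\rho(w)^p<\infty .
\end{equation}

Consider four sequences $z^{ij}=a_iwx_j$, $i,j\in\{1,2\}$, with $w$ starting at position $0$. For a function $H$ on $\R^2$ put $\square_lH=\sum_{i,j}(-1)^{i+j}H(\pi\sigma^lz^{ij})$.

\begin{lem}\label{four}
We have $\sum_{l\in\Z}|\square_lH|\le C\|H\|_{C^2}\,\rho(w)$.
\end{lem}
\begin{proof}
Normalize $\|H\|_{C^2}=1$. For $l\le0$, pair the sequences with the same past. Then (H2) gives $|\square_lH|\le Ce^{-c|l|}r_u(w)$. Likewise $|\square_lH|\le Ce^{-c(l-|w|)}r_s(w)$ for $l\ge|w|$.

For $0\le l\le|w|$, write $w=w_1w_2$ with $|w_1|=l$, and put $f_l=r_s(w_1)r_u(w_2)$ and $v_l=\square_l\mathrm{id}\in\R^2$. The four points form a quadrilateral with sides $O(r_s(w_1))$ and $O(r_u(w_2))$. Taylor's formula gives
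$$\square_lH=dH(\pi\sigma^lz^{11})v_l+O(f_l).$$
Applied to $\cR$, this reads $v_{l+1}=d\cR\,v_l+O(f_l)$. We also know that $v_0=O(f_0)$ and $v_{|w|}=O(f_{|w|})$. Solving forwards for the stable component and backwards for the unstable one, we get $|v_l|\le C\sum_{l'}e^{-c|l-l'|}f_{l'}$. Now sum over $l$.
\end{proof}

We pass to one-sided sequences by Sinai's construction. Write $H_J=\sum_{l<J}H\circ\pi\circ\sigma^l$. Fix a past ending at each vertex, and let $\hat x\in\Sigma$ be the extension of $x\in\Sigma^+$ by this past. The \emph{roof} associated with $H$ is
$$\tau(x)=\lim_{J\to\infty}\left(H_{J+1}(\hat x)-H_J(\widehat{\sigma x})\right).$$
It depends linearly on $H$, and it equals $H\circ\pi$ if the latter depends only on the future. Its Birkhoff sums are $\tau_j(x)=\lim_J(H_{J+j}(\hat x)-H_J(\widehat{\sigma^jx}))$. Hence $\tau_j=H_j+O(1)$, and $\tau$ and $H$ have the same sums over periodic orbits. Lemma \ref{four} and (H2) give
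\begin{equation}\label{lip}
|\tau_{|u|}(uwx)-\tau_{|u|}(uwx')|\le C\|H\|_{C^2}\,\rho(w)
\end{equation}
for all words $u,w$. If $u_1,u_2$ have the same length $\ell$ and the same end vertices, then
\begin{equation}\label{mixed}
\sum_{i,j}(-1)^{i+j}\tau_\ell(u_ix_j)=\sum_{l\ge0}\sum_{i,j}(-1)^{i+j}H\left(\pi\sigma^l\widehat{u_ix_j}\right).
\end{equation}

For a continuous weight $g:\Sigma^+\to\C$ we define
$$\cD_g(z)=\exp\Bigg(-\sum_{j\ge1}\frac{z^j}{j}\sum_{\sigma^jx=x}\ \prod_{l<j}g(\sigma^lx)\Bigg).$$
If $\tau$ is the roof associated with the return time, then $\zeta_K(\lambda)=\cD_{e^{i\lambda\tau}}(1)$ for $\im\lambda$ large.

\subsection{The Random Time Change}\label{srandom}
The set $\pi[v]$ is at distance at least $ce^{-C|v|}$ from the rest of $K\cap S$. So we can choose $\chi_v\in C_c^\infty(\mathrm{int}\,S)$, equal to $1$ near $\pi[v]$ and to $0$ near the rest of $K\cap S$, with $\|\chi_v\|_{C^j}\le C_je^{Cj|v|}$.

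Let $\omega=(\xi_{v,0},\xi_{v,1},\xi_{v,2})_v$ consist of independent random variables with a common smooth density $\varpi$ supported in $[-1,1]$. Fix $\varepsilon>0$, put $\varepsilon_\ell=\varepsilon/\ell!$, and define
\begin{equation}\label{field}
H_\omega(y_1,y_2)=\sum_{|v|\ge1}\varepsilon_{|v|}\,\chi_v(y_1,y_2)\,(\xi_{v,0}+\xi_{v,1}y_1+\xi_{v,2}y_2).
\end{equation}
The series converges in $C^\infty$, uniformly in $\omega$. Take a short embedded flow box $S\times[0,t_0]$ and $b\in C_c^\infty((0,t_0))$ with integral one. Put $\psi_\omega(\phi_t(y))=b(t)H_\omega(y)$ in the box and $\psi_\omega=0$ elsewhere. The return time of $X/(f+\psi_\omega)$ is then $F+H_\omega$, where $F$ is the return time of $X/f$.

Fix $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and integral one. Let $\E_\lambda$ denote the average over real $\lambda$ with density $T^{-1}\chi(\lambda/T)$. We shall see in Lemma \ref{det} that $\cD_{e^{i\lambda\tau}}(1)$ is defined for real $\lambda$. Theorem \ref{main} rests on the following estimate.

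\begin{prop}\label{key}
Let $F\in C_c^\infty(\R^2;\R)$ and let $\tau$ be the roof associated with $F+H_\omega$. For large $T$, with probability at least $1-\exp(-\frac12(\log T)^{4/5})$,
$$\E_\lambda\log|\cD_{e^{i\lambda\tau}}(1)|\ge T^\delta\exp\left(-C(\log T)^{9/10}\right).$$
\end{prop}

In Section \ref{supper} we prove Theorem \ref{upper} and deduce Theorem \ref{main} from Proposition \ref{key}. The proposition is proved in Section \ref{slower}, and Theorem \ref{contact} in Section \ref{scontact}.

\subsection{The Method}
At frequency $T$ the transfer operator behaves like a matrix of size $T^\delta$. The difficulty is that this matrix could be almost nilpotent. We use the terms of \eqref{field} in three ways.

Terms attached to words of length about $(\log T)^{2/3}$ act as uniform random phases. By subharmonicity they let us discard all orbits outside a convenient subsystem. The linear terms at the same scale force one period of this subsystem, of length about $(\log T)^{11/10}$, to have $T^{\delta-o(1)}$ singular values of size at least $\exp(c(\log T)^{11/10})$. Finally, terms attached to words of length about $\log T$ connect the end of a period to its beginning. They have size $\exp(-C\log T\log\log T)$, which is enough to turn such large singular values into eigenvalues.

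Several ingredients have antecedents. The upper bound uses a kneading operator in the spirit of Baladi and Ruelle \cite{baru}. Subharmonicity in a parameter was used for generic lower bounds on resonances by Christiansen and Hislop \cite{ch} and by Bandtlow and Naud \cite{bn}. That very small random perturbations restore Weyl laws for non-normal operators is an idea of Hager and Sj\"ostrand \cite{hs}. Perturbations by series of locally constant functions occur in the work of Dolgopyat \cite{dol} and of J\'ez\'equel \cite{jez}.

\section{Proof of Theorem \ref{upper}}\label{supper}

\begin{lem}\label{det}
There is $\kappa>0$ with the following property. Suppose that $B\ge2$ and
$$|g|\le e^\kappa,\qquad |g(ewx)-g(ewx')|\le B\rho(w)$$
for all letters $e$ and words $w$. Then $\cD_g$ extends holomorphically to $|z|<e^{2\kappa}$, and $\log|\cD_g|\le C_pB^p$ there for every $p>\delta$. If $g$ depends holomorphically on a parameter and these hypotheses hold locally uniformly, then so does $\cD_g(z)$.
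\end{lem}
\begin{proof}
By \eqref{rho} we can choose $\kappa$ with $\sum_ue^{3\kappa|u|}\rho(u)<\infty$. We may assume $p<1$. Extend every word by a fixed future depending only on its last vertex, and so regard $g$ as a function on words.

Fix $\ell$. On functions of words of length at most $\ell$, with the supremum norm, define
$$\mathcal Lf(w)=z\sum_eg(\overline{ew})f(\overline{ew}),$$
where the bar means truncation to the first $\ell$ letters. Words shorter than $\ell$ do not contribute to $\tr\,\mathcal L^j$. So the Taylor coefficients of $\det(1-\mathcal L)$ converge to those of $\cD_g$ as $\ell\to\infty$. By Vitali's theorem it suffices to bound $\det(1-\mathcal L)$ uniformly in $\ell$.

Let $w^-$ be $w$ without its last letter. Put $c_w(f)=f(w)-f(w^-)$, and $c_w(f)=f(w)$ if $w$ is empty. These are linear coordinates, and $f=\sum_wc_w(f)1_w$, where $1_w$ is the indicator of the words starting with $w$. We have $c_w(\mathcal Lf)=0$ if $|w|=\ell$, and
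$$c_w(\mathcal Lf)=z\sum_eg(ew)c_{ew}(f)+z\sum_ec_{ew}(g)f(ew^-),\qquad 1\le|w|<\ell .$$
The first sum defines a nilpotent operator $\mathcal S$. Therefore $\det(1-\mathcal L)=\det(1-\mathcal K)$, where
$$\mathcal K=(1-\mathcal S)^{-1}(\mathcal L-\mathcal S),\qquad \mathcal Kf=\sum_w\gamma_w(f)1_w.$$
Summing the Neumann series, we find $\|\gamma_w\|\le C$ for empty $w$, and otherwise
$$\|\gamma_w\|\le CB\sum_ue^{3\kappa|u|}\rho(uw^-)\le CB\rho(w^-).$$

Call $w$ large if $\|\gamma_w\|>\frac12(|w|+2)^{-2}$. By \eqref{rho} there are at most $C_pB^p$ large words, and the sum of $\|\gamma_w\|$ over the other words is at most $C_pB^p$. Let $\mathcal K'$ be the part of $\mathcal K$ coming from the other words. Then $\|\mathcal K'\|\le\frac12$ and
$$|\tr\,\mathcal K'^j|\le\sum_{w\text{ not large}}|\gamma_w(\mathcal K'^{j-1}1_w)|\le C_pB^p\,2^{1-j}.$$
Hence $\log|\det(1-\mathcal K')|\le C_pB^p$. The operator $(1-\mathcal K')^{-1}(\mathcal K-\mathcal K')$ has rank at most $C_pB^p$ and norm at most $CB$. So $\log|\det(1-\mathcal K)|\le C_pB^p\log B$. The logarithm is absorbed by changing $p$.
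\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\tau$ be the roof associated with the return time. For large $q$, the function $\tilde\tau=\tau_q/q$ is positive. It has the same periodic sums as $\tau$, and by \eqref{lip} and (H1) it satisfies $|\tilde\tau(ewx)-\tilde\tau(ewx')|\le C\rho(w)$. Apply Lemma \ref{det} to $g=e^{i\lambda\tilde\tau}$. For some $\sigma_0>0$, the function $\zeta_K$ is holomorphic in $\im\lambda>-\sigma_0$, and there
\begin{equation}\label{growth}
\log|\zeta_K(\lambda)|\le C_p(1+|\lambda|)^p .
\end{equation}
Moreover $\log\zeta_K\to0$ exponentially as $\im\lambda\to\infty$, uniformly in $\re\lambda$. Jensen's formula on the disc with centre $T+iA$ and radius $A+\sigma_0/2$, for a large constant $A$, gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
Put $u=\log|\zeta_K|$. The sub-mean value inequality on the same discs, together with \eqref{growth} and the decay of $u$, gives
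$$\int_{T}^{2T}\!\!\int_0^\infty y\,|u(x+iy)|\,dy\,dx=O(T^{1+p}).$$
Apply Green's formula in the upper half-plane to $u$ and $y\chi(x/T)$. With the sum running over the zeros, we get
$$2\pi\sum_{\im\lambda_j>0}\chi(\re\lambda_j/T)\,\im\lambda_j=T\,\E_\lambda\log|\zeta_K(\lambda)|+O(T^{p-1}).$$
The left side is at most $C\cN(2T)$. Proposition \ref{key} and the Borel--Cantelli lemma give \eqref{lower} along powers of two, and hence for all large $T$. Together with Theorem \ref{upper} this gives \eqref{weyl}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{slower}

Throughout this section $T$ is large, and constants do not depend on $T$ or $\omega$. We put
$$n=\log T,\quad t=n^{2/3},\quad D=e^t,\quad k=\left\lceil(n+n^{4/5})/t\right\rceil,\quad R=\lfloor n^{1/10}\rfloor .$$
Thus
\begin{equation}\label{Dk}
Te^{n^{4/5}}\le D^k\le Te^{2n^{4/5}},
\end{equation}
and $C^k\le D$ for every fixed $C$. The functions $F+H_\omega$ are bounded in $C^2$, also when some of the random variables are set to zero. So \eqref{lip} holds uniformly for all the roofs below.

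\subsection{A Periodic Subsystem}

\begin{lem}\label{blocks}
There are $L\asymp t$ and a set $\mathcal A$ of loops of length $L$ at a fixed vertex, called blocks, such that:
\begin{enumerate}
\item $D^\delta e^{-C\sqrt t}\le|\mathcal A|\le CD^\delta$;
\item $r_u(A)\asymp D^{-1}$ and $r_s(A)\le CD^{-1}$ for $A\in\mathcal A$;
\item all blocks have the same first $2q$ letters, where $q=\lceil\sqrt t\,\rceil$;
\item a block occurs in a concatenation of blocks only as one of its factors.
\end{enumerate}
\end{lem}
\begin{proof}
Take the words starting at the chosen vertex which are minimal with $r_u\le D^{-1}$, and close them up by paths of bounded length. By (H1) and (H3) this gives $\asymp D^\delta$ loops with $r_u\asymp D^{-1}$. Similarly, at most $C(D/C_1)^{\delta_s}$ words have $r_s>C_1/D$. Since $\delta_s\le\delta$, half of our loops satisfy (2) if $C_1$ is large. At least $cD^\delta/t$ of these have a common length $L\asymp t$.

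Suppose that the $q$ letters starting at positions $i<j$ of a sequence coincide. Then the first $j$ letters determine the next $q$, so this event has $\mu_u$-measure at most $Ce^{-cq}$. Hence at most $Ct^2e^{-cq}D^\delta$ of our loops contain a repeated subword of length $q$. We discard them. By pigeonholing we then arrange (1) and (3).

Write the common prefix as $p_1p_2$ with $|p_1|=|p_2|=q$. Suppose that a block occurs in $A'A''$ at an offset $0<j<L$. If $j\le L-q$, then $p_1$ occurs twice in $A'$. Otherwise $p_2$ occurs twice in $A''$. Both are excluded, which proves (4).
\end{proof}

By (H1) and \eqref{rho},
\begin{equation}\label{rhoblock}
\rho(w)\le D^2(C/D)^j\quad\text{if $w$ starts with $j$ blocks.}
\end{equation}

Choose $(R+1)k$ disjoint subsets of $\mathcal A$, each of size $m=\lfloor|\mathcal A|/((R+13)k)\rfloor$. We call their elements \emph{free} blocks. Choose $12k$ further distinct blocks, and let $\sP$ be their concatenation. Arrange the subsets in $R+1$ ordered groups of $k$. For $0\le i\le R$, let $\cW_i$ be the set of words formed by taking one block from each subset of the $i$th group, in order. Each $\cW_i$ has $N=m^k$ elements, and
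\begin{equation}\label{N}
m\le CD^\delta,\qquad T^\delta e^{-Cn^{2/3}}\le N\le T^{\delta+o(1)}\le T .
\end{equation}

A \emph{period} is a word
$$U=\sP\,W_0W_1\cdots W_R,\qquad W_i\in\cW_i .$$
All periods have length $\ell_*=(R+13)kL$. Let $Z\subset\Sigma^+$ be the set of infinite concatenations of periods. Under $\sigma^{\ell_*}$ it is a full shift on $N^{R+1}$ symbols.

Call a word of length $2L$ \emph{allowed} if it occurs in a sequence of $Z$. An allowed word contains a whole block. By Lemma \ref{blocks}(4), an allowed word which starts with a block continues with a block of the next type. So a periodic sequence whose subwords of length $2L$ are all allowed has exactly one of its first $\ell_*$ shifts in $Z$.

Finally, the $N^2$ words $W_R\,\sP\,W_0$, of length $14kL\asymp n$, are called \emph{closing words}.

\subsection{Discarding the Other Orbits}
We first replace the variables $\xi_{v,0}$ with $|v|=2L$ by uniform phases. The symbol $\E_\theta$ denotes the Haar average over a torus.

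\begin{lem}\label{sieve}
Let $\xi_v$, $v\in I$, be independent with density $\varpi$, and let $T\eta\ge|I|\ge1$. Let $f_\lambda$ be a measurable family of functions on the torus $\{|\theta_v|=1\}^I$, with $\E_\theta|f_\lambda|^2\le V^2$. Then
$$\E_\xi\left|\E_\lambda f_\lambda\big((e^{i\lambda\eta\xi_v})_v\big)-\E_\lambda\E_\theta f_\lambda\right|^2\le \frac{CV^2}{T\eta}.$$
\end{lem}
\begin{proof}
We have $|\hat\varpi(s)|\le\min(1,Cs^{-2})$. Hence for $a\in\R$ and $\lambda'\in[T,2T]$,
$$s(a,\lambda'):=\sum_{j\in\Z}|\hat\varpi(\eta(a-\lambda'j))|\le1+C(T\eta)^{-2}.$$
In particular, the law of $(e^{i\lambda\eta\xi_v})_v$ has bounded density with respect to Haar measure. So we may assume that the $f_\lambda$ are trigonometric polynomials.

If $|a|\ge T$, then $\E_{\lambda'}s(a,\lambda')\le C/(T\eta)$. Indeed, each $j$ with $|a|/4T\le|j|\le2|a|/T$ contributes at most $C/(T\eta|j|)$. For the other $j$ we have $|a-\lambda'j|\ge c(|a|+T|j|)$.

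The left side in the lemma is at most
$$\E_\lambda\E_{\lambda'}\sum_{\mathbf j,\mathbf j'\in\Z^I\setminus0}|\hat f_\lambda(\mathbf j)|\,|\hat f_{\lambda'}(\mathbf j')|\prod_v|\hat\varpi(\eta(\lambda j_v-\lambda'j'_v))|.$$
By Schur's test this is at most $V^2\sup_{\lambda,\,\mathbf j\ne0}\E_{\lambda'}\prod_vs(\lambda j_v,\lambda')$. Use the second bound on $s$ for one index with $j_v\ne0$, and the first bound for all the others.
\end{proof}

Let $\tau'$ be the roof obtained by setting $\xi_{v,0}=0$ for $|v|=2L$. Given numbers $|\theta_v|\le1$ indexed by these words, consider the weight equal to $\theta_ve^{i\lambda\tau'}$ on $[v]$. Write $\cD(z;\lambda,\theta)$ for its determinant. The choice $\theta_v=e^{i\lambda\varepsilon_{2L}\xi_{v,0}}$ gives back $\cD_{e^{i\lambda\tau}}$.

Fix $p$ with $\delta<p<\min(1,\delta+\frac1{10})$. Since $e^{CL}\le T$, Lemma \ref{det} applies with $B=CT$ and gives
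\begin{equation}\label{apriori}
\log|\cD(z;\lambda,\theta)|\le CT^p,\qquad|z|<e^{2\kappa}.
\end{equation}
As $\cD(0;\lambda,\theta)=1$, Jensen's formula and Harnack's inequality show that $\log|\cD|$ has $L^2$ norm $O(T^p)$ on $|z|=1$. Rotating $z$ is the same as rotating all the $\theta_v$. So $f_\lambda(\theta)=\log|\cD(1;\lambda,\theta)|$ has $L^2$ norm $O(T^p)$ on the torus.

There are $T^{o(1)}$ words of length $2L$, and $\varepsilon_{2L}=T^{-o(1)}$. We apply Lemma \ref{sieve} conditionally on the other variables. With probability at least $1-T^{-1/2}$,
\begin{equation}\label{step1}
\E_\lambda\log|\cD_{e^{i\lambda\tau}}(1)|\ge\E_\lambda\E_\theta\log|\cD(1;\lambda,\theta)|-T^{\delta-1/10}.
\end{equation}

Now multiply $\theta_v$ by a common factor $\zeta$, $|\zeta|\le1$, for all $v$ which are not allowed. The function $\log|\cD(1)|$ is subharmonic in $\zeta$, and $|\zeta|=1$ preserves Haar measure. So the average in \eqref{step1} can only decrease if we set these $\theta_v$ to zero. Only the orbits through $Z$ then remain.

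Haar measure is also preserved by two further operations. We may rotate all $\theta_v$ together. We may also multiply $\theta_v$ by a phase $\beta_A$ whenever $v$ starts with the free block $A$. We take the $\beta_A$ independent and uniform, and let $\beta(U)$ be their product over the free blocks of $U$. The functions $\beta(U)$ are orthonormal.

To describe the result, let $\tau''$ be obtained from $\tau'$ by also setting $\xi_{v,0}=0$ for the closing words. Put
$$g=\theta_ve^{i\lambda\tau''}\ \text{ on }[v],\qquad g(u;x)=\prod_{l<|u|}g(\sigma^lux),$$
where $|\theta_v|=1$. By \eqref{lip},
\begin{equation}\label{glip}
|g(u;wx)-g(u;wx')|\le CT\rho(w)\quad\text{if }|w|\ge2L .
\end{equation}
For $x\in Z$, let $W_0(x)$ be the word of $\cW_0$ which follows the initial $\sP$. For complex numbers $y=(y(W_R,W_0))$, define a transfer operator on $Z$ by
\begin{equation}\label{T}
\cT_yf(x)=\sum_{U=\sP W_0\cdots W_R}y(W_R,W_0(x))\,\beta(U)\,g(U;x)f(Ux).
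\end{equation}
Let $\cZ_y(z)=\sum_jc_j(y)z^j$ be the determinant of its weight on the full shift $Z$. Each $c_j$ is a homogeneous polynomial of degree $j$ in $y$, and $c_0=1$.

By Lemma \ref{blocks}(4), a sequence in $Z$ contains exactly one closing word per period. So the determinant of the remaining orbits is $\cZ_{y_\omega}(z^{\ell_*})$, where
\begin{equation}\label{yomega}
y_\omega(W_R,W_0)=\exp\left(i\lambda\,\varepsilon_{14kL}\,\xi_{W_R\sP W_0,\,0}\right).
\end{equation}
We have shown that
\begin{equation}\label{step2}
\E_\theta\log|\cD(1;\lambda,\theta)|\ge\E_\theta\E_\beta J,\qquad J:=\frac1{2\pi}\int_0^{2\pi}\log|\cZ_{y_\omega}(e^{is})|\,ds .
\end{equation}
Note that $J\ge0$ by Jensen's formula. Note also that the polynomials $c_j$ do not depend on the random variables in \eqref{yomega}.

\subsection{Singular Values}
Let $x^\circ$ be the infinite repetition of one block of $\sP$. For $1\le i\le R$ define $N\times N$ matrices with unimodular entries,
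$$\Omega_i(W,W')=g(W;W'x^\circ),\qquad W\in\cW_{i-1},\ W'\in\cW_i .$$
We write $\|\cdot\|_2$ and $\|\cdot\|_4$ for Schatten norms, and $s_1\ge s_2\ge\cdots$ for singular values.

\begin{lem}\label{schatten}
For all $\theta$ and $i$ we have $\E_\omega\E_\lambda\|\Omega_i\|_4^4\le N^3e^{3n^{4/5}}$.
\end{lem}
\begin{proof}
The quantity $\|\Omega_i\|_4^4$ is a sum over $W_1,W_2\in\cW_{i-1}$ and $W_1',W_2'\in\cW_i$. Each term is $e^{i\lambda\Delta}$ times a unimodular product of the $\theta_v$ and their conjugates, where
\begin{equation}\label{Delta}
\Delta=\sum_{a,b=1}^2(-1)^{a+b}\tau''_{kL}(W_aW_b'x^\circ).
\end{equation}
At most $2N^3$ terms have $W_1=W_2$ or $W_1'=W_2'$. For any other term, let $j<k$ be the number of common final blocks of $W_1,W_2$, and $j'<k$ the number of common initial blocks of $W_1',W_2'$. We claim that
\begin{equation}\label{osc}
|\E_\omega\E_\lambda e^{i\lambda\Delta}|\le\min\left(1,\ e^{Ct\log t}\,D^{j+j'}/T\right).
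\end{equation}

Let $A$ be the last block of $W_1$ which differs from the corresponding block of $W_2$. By Lemma \ref{blocks}(4), it occurs exactly once in $W_1W_b'x^\circ$ and never in $W_2W_b'x^\circ$. By \eqref{mixed}, $\Delta$ is an affine function of $(\xi_{A,1},\xi_{A,2})$ with gradient $\varepsilon_L(\pi z-\pi z')$. Here $z,z'$ are the extensions of $W_1W_1'x^\circ$ and $W_1W_2'x^\circ$, shifted to the start of $A$. They have the same past, and their futures differ within $j+j'+2$ blocks. By (H2) the gradient has length at least $\varepsilon_L(c/D)^{j+j'+2}$. Integrating over these two variables gives \eqref{osc}.

At most $N^4m^{-j-j'}$ terms have given $j,j'$. Since $m\le D$, we have
$$m^{-j-j'}\min(1,D^{j+j'-k})\le m^{-k}=N^{-1}.$$
By \eqref{Dk}, the total is at most $2N^3+k^2N^3e^{Ct\log t+2n^{4/5}}$.
\end{proof}

Call $(\lambda,\theta)$ \emph{regular} if $\sum_i\|\Omega_i\|_4^4\le N^3e^{4n^{4/5}}$. By Markov's inequality, with probability at least $1-2Re^{-n^{4/5}}$,
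\begin{equation}\label{half}
\text{the regular pairs $(\lambda,\theta)$ have measure at least }\tfrac12 .
\end{equation}

Let $x_*\in Z$ be the infinite repetition of one period. Define the $N\times N$ matrix
$$G(W_0,W_R)=\sum_{W_1,\dots,W_{R-1}}\beta(U)\,g(U;x_*),\qquad U=\sP W_0\cdots W_R,$$
and put
$$\Lambda=e^{3n^{4/5}},\qquad\nu=\lfloor N\Lambda^{-2R}/4\rfloor,\qquad\Lambda_0=N^{R/2}/3 .$$
Then $\Lambda^{2R}\le e^{6n^{9/10}}$ and $\log\Lambda_0\ge cn^{11/10}$.

\begin{lem}\label{singular}
If $(\lambda,\theta)$ is regular, then $s_\nu(G)\ge\Lambda_0$ on a set of $\beta$ of measure at least $\Lambda^{-2R}/3$.
\end{lem}
\begin{proof}
Factor $g(U;x_*)$ along $\sP,W_0,\dots,W_R$. By \eqref{glip}, \eqref{rhoblock} and \eqref{Dk}, each factor is determined by its own word and the next one, up to an error $\eta=e^{-n^{4/5}/2}$. By orthonormality of the $\beta(U)$,
$$G=B_0\Omega_1B_1\Omega_2\cdots B_{R-1}\Omega_RB_R+G_1,\qquad\E_\beta\|G_1\|_2^2\le C(R\eta)^2N^{R+1}.$$
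Here the $B_i$ are diagonal and unitary. The entry of $B_i$ at $W$ is the product of the $\beta_A$ over the blocks of $W$, times a factor independent of $\beta$.

Write $\Omega_i=\Omega_i'+\Omega_i''$, where $\Omega_i''$ is the part of the singular value decomposition above $\Lambda\sqrt N$. Regularity gives
$$\|\Omega_i''\|_2^2\le\|\Omega_i\|_4^4/(\Lambda^2N)\le N^2e^{-2n^{4/5}}.$$
Since $\Omega_i'$ is $\Omega_i$ times an orthogonal projection, its rows have squared length at most $N$.

Put $G'=B_0\Omega_1'B_1\cdots\Omega_R'B_R$. The difference of the two products is the sum of $R$ terms
$$B_0\Omega_1\cdots B_{i-1}\Omega_i''B_i\Omega_{i+1}'\cdots\Omega_R'B_R.$$
By orthonormality, the expected squared norm $\|\cdot\|_2^2$ of such a term is the sum over $W_0,\dots,W_R$ of the product of the squared moduli of the entries. This is at most $N^{R-1}\|\Omega_i''\|_2^2$. Hence $G=G'+G''$ with
$$\|G'\|\le(\Lambda\sqrt N)^R,\qquad\E_\beta\|G''\|_2^2=o(N^{R+1}),\qquad\E_\beta\|G\|_2^2=N^{R+1}.$$

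The random variable $\|G'\|_2^2-100\|G''\|_2^2$ has mean $(1+o(1))N^{R+1}$ and never exceeds $N^{R+1}\Lambda^{2R}$. So it is at least $N^{R+1}/2$ with probability at least $\Lambda^{-2R}/3$.

On this event, the $\nu$ largest singular values of $G'$ carry at most half of $\|G'\|_2^2$. The $\|\cdot\|_2$-distance from $G$ to the matrices of rank $\nu$ is therefore at least
$$\left(\tfrac1{\sqrt2}-\tfrac1{10}\right)\|G'\|_2\ge\tfrac13N^{(R+1)/2}.$$
This distance is also at most $\sqrt N\,s_\nu(G)$.
\end{proof}

\subsection{From Singular Values to Zeros}
We next show that a suitable choice of $y$ produces many zeros of $\cZ_y$. We use the following theorem of Haydn \cite{haydn}; see also \cite[Theorem 2.4]{baladi}. Consider a full shift on $N'$ symbols and a nowhere vanishing weight of modulus at most one, Lipschitz for the symbolic metric with parameter $\vartheta'$. Its determinant is holomorphic for $|z|<1/(N'\vartheta')$. The zeros in that disc are the reciprocals of the eigenvalues of the transfer operator on Lipschitz functions, with the same algebraic multiplicities.

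\begin{lem}\label{zeros}
If $(\lambda,\theta)$ is regular, then for a set of $\beta$ of measure at least $\Lambda^{-2R}/4$ there is $j\ge1$ with
$$\max_{\|y\|_\infty\le1}|c_j(y)|\ge\tfrac12\,4^\nu(\Lambda_0/16)^j .$$
\end{lem}
\begin{proof}
\textbf{The norm.} Regard a point of $Z$ as the sequence of its free blocks. In this proof, $v$ and $v'$ denote finite initial strings of free blocks, and $|v|$ is their number. Let $\mathrm{var}_jf$ be the largest oscillation of $f$ on the cylinders $[v]$ with $|v|=j$. Put
$$\vartheta=D^{-1/2},\qquad\|f\|=\|f\|_\infty+\sup_j\vartheta^{-j}\mathrm{var}_jf .$$
This norm is submultiplicative. It is equivalent to the Lipschitz norm on the full shift of periods with parameter $\vartheta'=\vartheta^{(R+1)k}$. A function of $W_0(x)$ which is bounded by one has norm at most $T$. Since $\delta<1$, \eqref{N} gives
\begin{equation}\label{ess}
\vartheta\sqrt m\le D^{-c},\qquad N^{R+1}\vartheta'\le N^{R/2}T^{-cR}.
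\end{equation}

Let $x_v$ be the point which starts with $v$ and otherwise agrees with $x_*$. Put $a_v(f)=f(x_v)-f(x_{v^-})$ and $a_\emptyset(f)=f(x_*)$. Then $f=\sum_va_v(f)1_{[v]}$, and
\begin{equation}\label{haar}
|a_v(f)|\le\vartheta^{|v|-1}\|f\|,\qquad\|f-f(x_*)\|\le C\sum_{j\ge1}\vartheta^{-j}\max_{|v|=j}|a_v(f)| .
\end{equation}

\noindent\textbf{Approximation by a finite matrix.} For $W\in\cW_R$ let
$$\cM_Wf(x)=\sum_{U:\,W_R=W}\beta(U)g(U;x)f(Ux),$$
so that $\cT_yf(x)=\sum_Wy(W,W_0(x))\cM_Wf(x)$. We claim that, outside a set of $\beta$ of measure $2/T$, all $f$ satisfy
\begin{equation}\label{Mbounds}
\sum_W|\cM_Wf(x_*)|\le T^3N^{R/2}\|f\|,\qquad\sum_W\|\cM_Wf-\cM_Wf(x_*)\|\le T^{-7}N^{R/2}\|f\|.
\end{equation}

Every point of $Z$ starts with the $12k$ blocks of $\sP$. So \eqref{glip}, \eqref{rhoblock} and \eqref{Dk} give
$$\mathrm{var}_j\,g(U;\cdot)\le T^{-11}(C/D)^j .$$
Write $f=\sum_{|v|\le(R+1)k}a_v(f)1_{[v]}+f^\flat$. Then $f^\flat(Ux)=f(Ux)-f(Ux_*)$. Hence $\cM_Wf^\flat(x_*)=0$ and
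$$\sum_W\|\cM_Wf^\flat\|\le CN^{R+1}\vartheta'\|f\|,$$
which is negligible by \eqref{ess}.

For $|v|\le(R+1)k$, the function $h_{v,W}=\cM_W1_{[v]}$ is a sum of at most $N_v=N^{R+1}m^{-|v|}$ terms $\beta(U)g(U;\cdot)$. Orthonormality gives $\E_\beta|h_{v,W}(x_*)|^2\le N_v$. It also gives
$$\E_\beta\max_{|v'|=j}|a_{v'}(h_{v,W})|\le m^{j/2}N_v^{1/2}\,T^{-11}(C/D)^{j-1},$$
where we bounded the maximum by the $\ell^2$ sum. By \eqref{haar} and \eqref{ess},
$$\E_\beta\|h_{v,W}-h_{v,W}(x_*)\|\le DT^{-11}N_v^{1/2}.$$
Finally, by \eqref{ess} again,
$$\sum_W\sum_v\vartheta^{|v|-1}N_v^{1/2}\le CD^{1/2}N^{3/2}N^{R/2}\le\tfrac12T^2N^{R/2}.$$
Apply Markov's inequality to the two sums $\sum_{W,v}\vartheta^{|v|-1}|h_{v,W}(x_*)|$ and $\sum_{W,v}\vartheta^{|v|-1}\|h_{v,W}-h_{v,W}(x_*)\|$, which do not involve $f$. This proves \eqref{Mbounds}.

\noindent\textbf{Choice of $y$.} Fix $\beta$ satisfying \eqref{Mbounds} and the conclusion of Lemma \ref{singular}. Such $\beta$ have measure at least $\Lambda^{-2R}/4$. Define maps to and from $\C^N$ by
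$$\mathcal Ff=(\cM_Wf(x_*))_{W\in\cW_R},\qquad(\mathcal Ea)(x)=a_{W_0(x)} .$$
Then $\|\mathcal F\|\le T^3N^{R/2}$, $\|\mathcal E\|\le T$, and $\mathcal F\mathcal E$ is the transpose of $G$.

Since $s_\nu(G)\ge\Lambda_0$, there is a matrix $Y$ with $\|Y\|\le1$ and $\mathcal F\mathcal EY=\Lambda_0\Pi$, where $\Pi$ is an orthogonal projection of rank $\nu$. Take $y(W_R,W_0)=Y(W_0,W_R)$. By \eqref{Mbounds},
$$\|\cT_y-\mathcal EY\mathcal F\|\le T^{-6}N^{R/2}.$$
The only nonzero eigenvalue of $\mathcal EY\mathcal F$ is $\Lambda_0$, with algebraic multiplicity $\nu$. On the circle $|\zeta-\Lambda_0|=\Lambda_0/2$ its resolvent is
$$\zeta^{-1}\left(1+\mathcal EY(\zeta-\Lambda_0\Pi)^{-1}\mathcal F\right),$$
which has norm at most $CT^4/\Lambda_0$. So $\cT_y$ has $\nu$ eigenvalues inside this circle. This persists when we perturb $y$ slightly, within $\|y\|_\infty\le1$, to make all its entries nonzero.

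By Haydn's theorem and \eqref{ess}, $\cZ_y$ is holomorphic for $|z|\le8/\Lambda_0$ and has at least $\nu$ zeros in $|z|\le2/\Lambda_0$. Jensen's formula gives $\sum_j|c_j(y)|(8/\Lambda_0)^j\ge4^\nu$. Some term of this sum is at least $4^\nu2^{-j-1}$, and it is not the term $j=0$.
\end{proof}

The actual values \eqref{yomega} lie in a very short arc near $1$, far from the point $y$ just chosen. The next lemma measures the cost of this.

\begin{lem}\label{remez}
Let $\lambda\in[T,2T]$, and let $c$ be a fixed homogeneous polynomial of degree $j\ge1$ in $y$. With probability at least $1-C/T$,
$$|c(y_\omega)|\ge e^{-Cjn\log n}\max_{\|y\|_\infty\le1}|c(y)|.$$
\end{lem}
\begin{proof}
Normalize the maximum to be one. It is attained at a point $e^{i\varphi^*}$ with $\varphi^*\in[-\pi,\pi]^{N^2}$. Put $\eta=\varepsilon_{14kL}$, so that $e^{-Cn\log n}\le\eta\le1/T$. Write $y_\omega=e^{i\varphi}$, where the coordinates of $\varphi$ are the $\lambda\eta\xi_{v,0}$.

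The entire function $h(s)=c(e^{i((1-s)\varphi+s\varphi^*)})$ satisfies $|h(s)|\le e^{Cj|s|}$ and $|h(1)|=1$. By Cartan's estimate \cite[Lecture 11]{levin}, for $0<\epsilon\le\frac12$ the set of $s\in[0,1]$ with $|h(s)|\le\epsilon^{Cj}$ has measure at most $\epsilon$.

Take $\epsilon=\eta T^{-3}$, and let $s$ be uniform in $[0,\eta T^{-2}]$ and independent of $\varphi$. Then $|h(s)|\ge e^{-Cjn\log n}$ with probability at least $1-1/T$. Since $\varpi$ is smooth, the laws of $\varphi$ and $(1-s)\varphi+s\varphi^*$ differ in total variation by at most $CN^2s/(T\eta)\le C/T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Fix all random variables except those in \eqref{yomega} and the $\xi_{v,0}$ with $|v|=2L$, and suppose that \eqref{half} holds. Let $\mathcal G$ be the set of $(\lambda,\theta,\beta)$ for which the conclusion of Lemma \ref{zeros} holds. It has measure at least $\Lambda^{-2R}/8$. Neither $\mathcal G$ nor the least admissible index $j$ depends on the variables not yet fixed.

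Apply Lemma \ref{remez} at each point of $\mathcal G$, and then Fubini's theorem and Markov's inequality. With probability at least $1-C\Lambda^{2R}/T$, a subset of $\mathcal G$ of measure at least $\Lambda^{-2R}/16$ satisfies
\begin{equation}\label{bigcoef}
|c_j(y_\omega)|\ge\tfrac12\,4^\nu\left(\Lambda_0e^{-Cn\log n}\right)^j\ge4^\nu T^j .
\end{equation}
The last inequality uses $\log\Lambda_0\ge cn^{11/10}$.

By \eqref{apriori}, $\log|\cZ_{y_\omega}|\le T$ on the closed unit disc. Since $J\ge0$, the mean of $\big|\log|\cZ_{y_\omega}|\big|$ over the unit circle is at most $2T$. The Poisson inequality gives $\log|\cZ_{y_\omega}(z)|\le J+CT|z|$ for $|z|\le\frac12$. Cauchy's estimate on $|z|=1/T$ then gives $|c_j(y_\omega)|\le e^{J+C}T^j$. So \eqref{bigcoef} implies $J\ge\nu$.

Since $J\ge0$ everywhere, \eqref{N} now yields
$$\E_\lambda\E_\theta\E_\beta J\ge\nu\Lambda^{-2R}/16\ge T^\delta e^{-Cn^{9/10}}.$$
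Combine this with \eqref{step2} and \eqref{step1}. The excluded events have total probability at most
$$T^{-1/2}+2Re^{-n^{4/5}}+C\Lambda^{2R}/T\le e^{-n^{4/5}/2}.\qedhere$$
\end{proof}

\section{Reeb Flows on a Contact $3$-Manifold}\label{scontact}

In this section $X$ is the Reeb vector field of $\alpha$, and $F$ is its return time. The map $\cR$ preserves the area form $d\alpha|_S$. Hence $r_s\asymp r_u$ and $\delta_s=\delta_u$.

We keep only the constant terms in \eqref{field}, setting $\xi_{v,1}=\xi_{v,2}=0$. Then $dH_\omega=0$ on $K\cap S$. Define
$$\alpha_\omega=\alpha+\psi_\omega\,dt$$
in the flow box, and $\alpha_\omega=\alpha$ elsewhere. For small $\varepsilon$ this is a contact form close to $\alpha$. Along $K$ we have $d\alpha_\omega=d\alpha$ and $\alpha_\omega(X)=1+\psi_\omega$. So its Reeb vector field equals $X/(1+\psi_\omega)$ on $K$. Thus $K$ is its own hyperbolic continuation, and its zeta function is that of the time change.

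The variables $\xi_{v,1},\xi_{v,2}$ were used only to prove \eqref{osc}. So Theorem \ref{contact} follows from the proof of Theorem \ref{main} and the next lemma, in which the contact structure takes their place.

\begin{lem}
In the present setting \eqref{osc} holds for large $T$, even without averaging over $\omega$.
\end{lem}
\begin{proof}
Let $w$ be the longest common suffix of $W_1,W_2$, followed by the longest common prefix of $W_1',W_2'$. By Lemma \ref{blocks}(3), $|w|\ge q$. Also $r_u(w)\ge(c/D)^{j+j'+2}$. Since $|\E_\lambda e^{i\lambda\Delta}|\le C/(T|\Delta|)$, it suffices to prove that $|\Delta|\ge c\,r_u(w)$.

By \eqref{mixed}, $\Delta$ is the sum of the mixed differences of $F+H_\omega$, with some random variables set to zero, over all positions from the start of $W_a$ onwards. Consider first the sum of the mixed differences of $F$ over all positions in $\Z$. We have $\cR^*\alpha-\alpha=dF$ on $S$ near $K$. Telescoping along stable and unstable arcs shows that this sum is, up to sign, the integral of $\alpha$ around the quadrilateral of stable and unstable arcs joining the four points. By Stokes' theorem it is the $d\alpha$-area of that quadrilateral.

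Compute the area in the middle of $w=w_1w_2$. The stable and unstable laminations of a smooth surface horseshoe extend to $C^1$ foliations \cite[Appendix 1]{pt}. So by (H2) the area is comparable to $r_s(w_1)r_u(w_2)\asymp r_u(w)$.

It remains to bound two errors. The words $W_1,W_2$ agree in their first $q$ letters and are different, so $w$ begins at least $q$ letters after their start. By (H2), the positions before their start contribute $O(e^{-cq}r_u(w))$.

Next, the mixed difference of an indicator $1_{[v]}$ vanishes unless the window of length $|v|$ contains $w$ together with a letter on each side. So the random terms contribute at most $4\sum_{\ell>|w|}\ell\,\varepsilon_\ell$. By (H1) this is $o(r_u(w))$ as $q\to\infty$. Both errors are negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{afw} J.-F. Arnoldi, F. Faure and T. Weich, Asymptotic spectral gap and Weyl law for Ruelle resonances of open partially expanding maps, \emph{Ergodic Theory Dynam. Systems} 37 (2017).

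\bibitem{baladi} V. Baladi, \emph{Positive Transfer Operators and Decay of Correlations}, World Scientific, 2000.

\bibitem{baru} V. Baladi and D. Ruelle, Sharp determinants, \emph{Invent. Math.} 123 (1996).

\bibitem{bn} O. Bandtlow and F. Naud, Lower bounds for the Ruelle spectrum of analytic expanding circle maps, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem{bs} Y. Borns-Weil and S. Shen, Dynamical zeta functions in the nonorientable case, \emph{Nonlinearity} 34 (2021).

\bibitem{bowen} R. Bowen, One-dimensional hyperbolic sets for flows, \emph{J. Differential Equations} 12 (1972).

\bibitem{br} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).

\bibitem{ch} T. Christiansen and P. Hislop, The resonance counting function for Schr\"odinger operators with generic potentials, \emph{Math. Res. Lett.} 12 (2005).

\bibitem{dol} D. Dolgopyat, Prevalence of rapid mixing II: topological prevalence, \emph{Ergodic Theory Dynam. Systems} 20 (2000).

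\bibitem{dglong} S. Dyatlov and C. Guillarmou, Pollicott--Ruelle resonances for open systems, \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem{dgshort} S. Dyatlov and C. Guillarmou, Afterword: dynamical zeta functions for Axiom A flows, \emph{Bull. Amer. Math. Soc.} 55 (2018).

\bibitem{dz} S. Dyatlov and M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{ft} F. Faure and M. Tsujii, Fractal Weyl law for the Ruelle spectrum of Anosov flows, \emph{Ann. H. Lebesgue} 6 (2023).

\bibitem{glp} P. Giulietti, C. Liverani and M. Pollicott, Anosov flows and dynamical zeta functions, \emph{Ann. of Math.} 178 (2013).

\bibitem{glz} L. Guillop\'e, K. Lin and M. Zworski, The Selberg zeta function for convex co-compact Schottky groups, \emph{Comm. Math. Phys.} 245 (2004).

\bibitem{gz} L. Guillop\'e and M. Zworski, The wave trace for Riemann surfaces, \emph{Geom. Funct. Anal.} 9 (1999).

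\bibitem{hs} M. Hager and J. Sj\"ostrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, \emph{Math. Ann.} 342 (2008).

\bibitem{haydn} N. Haydn, Meromorphic extension of the zeta function for Axiom A flows, \emph{Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem{hsy} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{jez} M. J\'ez\'equel, Local and global trace formulae for smooth hyperbolic diffeomorphisms, \emph{J. Spectr. Theory} 10 (2020).

\bibitem{jt} L. Jin and Z. Tao, Counting Pollicott--Ruelle resonances for Axiom A flows, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{jz} L. Jin and M. Zworski, A local trace formula for Anosov flows, with appendices by F. Naud, \emph{Ann. Henri Poincar\'e} 18 (2017).

\bibitem{levin} B. Ya. Levin, \emph{Lectures on Entire Functions}, American Mathematical Society, 1996.

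\bibitem{lsz} W. Lu, S. Sridhar and M. Zworski, Fractal Weyl laws for chaotic open systems, \emph{Phys. Rev. Lett.} 91 (2003).

\bibitem{mm} H. McCluskey and A. Manning, Hausdorff dimension for horseshoes, \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem{nsz} S. Nonnenmacher, J. Sj\"ostrand and M. Zworski, Fractal Weyl law for open quantum chaotic maps, \emph{Ann. of Math.} 179 (2014).

\bibitem{nz} S. Nonnenmacher and M. Zworski, Distribution of resonances for open quantum maps, \emph{Comm. Math. Phys.} 269 (2007).

\bibitem{pt} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.

\bibitem{sj} J. Sj\"ostrand, Geometric bounds on the density of resonances for semiclassical problems, \emph{Duke Math. J.} 60 (1990).

\bibitem{smale} S. Smale, Differentiable dynamical systems, \emph{Bull. Amer. Math. Soc.} 73 (1967).

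\bibitem{zw99} M. Zworski, Dimension of the limit set and the density of resonances for convex co-compact hyperbolic surfaces, \emph{Invent. Math.} 136 (1999).

\bibitem{zw17} M. Zworski, Mathematical study of scattering resonances, \emph{Bull. Math. Sci.} 7 (2017).

\end{thebibliography}

\end{document}
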